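# Rapid decay and the Baum–Connes isomorphism for Hecke algebras of arbitrary Coxeter groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every Coxeter system of finite rank and every positive multiparameter $q$, we prove that the Hecke algebra has the rapid decay property and that the K-theory of the reduced Hecke C\*-algebra does not depend on $q$. This K-theory is assembled from the finite parabolic subalgebras. It is also the K-theory of a Banach algebra on which delocalised traces are continuous. As an application, all complete Kac–Moody groups over finite fields have property RD and satisfy the Baum–Connes conjecture.

## 1. Introduction

Let $(W,S)$ be a Coxeter system with $S$ finite and length function $\ell$. Let $q=(q_s)_{s\in S}$ be positive reals, equal on conjugate generators, and put $p_s=q_s^{1/2}-q_s^{-1/2}$. The Hecke algebra $H_p$ has basis $(T_w)_{w\in W}$, involution $T_w^*=T_{w^{-1}}$, and product
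$$T_sT_w=\begin{cases}T_{sw}&\text{if }\ell(sw)>\ell(w),\\ T_{sw}+p_sT_w&\text{if }\ell(sw)<\ell(w).\end{cases}$$
Declaring the basis orthonormal gives the regular representation on $\ell^2(W)$. The norm closure of $H_p$ is the reduced Hecke C\*-algebra $A_p=C^*_r(W,q)$. In particular $A_0=C_r^*(W)$.

Replacing $T_s$ by $-T_s$ on a conjugacy class of generators changes the sign of $p_s$. So it is enough to consider the set $\mathcal P_m$ of parameters with $0\le p_s\le m$, for an arbitrary fixed $m$. All structure constants are then nonnegative.

For $a=\sum a_wT_w$ and $\omega\ge 1+m$, put
$$|a|=\sum|a_w|T_w,\qquad \|a\|_\omega=\sum|a_w|\,\omega^{\ell(w)}.$$
This norm is submultiplicative and dominates the C\*-norm $\|a\|$. Let $B_p=\ell^1_\omega(W)$ be the resulting Banach algebra.

### Previous results

Apart from finite $W$ and $q=1$, the Schwartz algebra and the K-theory of $A_p$ were understood in two cases.

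* **Affine type.** The Schwartz algebra is described by Delorme and Opdam [DO]. Higson and Plymen conjectured that the K-theory is independent of $q$. Solleveld [S] proved this by representation theory, also for extended affine Weyl groups.
* **Right-angled type.** Caspers, Klisse and Larsen [CKL] proved rapid decay, and Raum and Skalski [RS] computed the K-theory, both using graph products. Nowak, Pooya, Raum and Skalski [NPRS] constructed smooth subalgebras. When $W$ is also hyperbolic, they extended the delocalised traces to such a subalgebra and paired them with K-theory.

In general neither a classification of representations nor a graph product decomposition is available.

### New results

**Theorem A.** *There are $C$ and $d$ such that, for all $p\in\mathcal P_m$ and all $a\in H_p$ supported in length at most $n$,*
$$\|a\|\le C(1+n)^d\|a\|_2. \tag{RD}$$
*The Schwartz space $\{a:\ (1+\ell)^ka\in\ell^2(W)\text{ for all }k\}$ is a dense, inverse-closed \*-subalgebra of $A_p$.*

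Let $\Sigma$ be the Davis complex, a cocompact classifying space for proper actions of $W$. Call $I\subseteq S$ *spherical* if $W_I$ is finite. Our main result is the following.

**Theorem B.**

1. *The algebras $A_p$ form a continuous field. Over any compact convex subset of $\mathcal P_m$, evaluation of sections at any point induces an isomorphism in K-theory. Hence there are canonical isomorphisms*
$$K_*(C_r^*(W,q))\cong K_*(C_r^*(W))\cong K_*^W(\Sigma).$$
2. *The inclusions of the finite parabolic subalgebras induce an equivalence of topological K-theory spectra*
$$\operatorname*{hocolim}_{I\text{ spherical}}\mathbf K(H_p(W_I))\longrightarrow\mathbf K(A_p).$$
3. *For every $\omega\ge1+m$, the inclusion $B_p\subseteq A_p$ induces an isomorphism in K-theory.*

Part 1 is the Higson–Plymen statement for all Coxeter groups. Part 2 is a Baum–Connes isomorphism for Hecke algebras. Part 3 is an Oka principle in the sense of Bost [Bo].

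**Theorem C.** *Let $G$ be a second countable locally compact group acting continuously, properly and Weyl-transitively on a locally finite building of type $(W,S)$. Then $G$ has property RD, and the assembly map $K_*^{\rm top}(G)\to K_*(C_r^*(G))$ is an isomorphism. In particular this holds for all complete Kac–Moody groups over finite fields.*

Earlier methods apply when the building is affine or hyperbolic, through Lafforgue's work, or when $G$ has the Haagerup property [HK]. Many of the groups in Theorem C have property (T) [DJ, CLT].

**Corollary D.**

1. *Let $\varphi$ be a trace on $H_p$ that is bounded on the set of $T_w$ with $w$ of minimal length in its conjugacy class. Then $\varphi$ extends continuously to $B_p$, and therefore pairs with $K_0(A_p)$.*
2. *Up to equivalence, $\ell^2(W)$ contains only finitely many irreducible representations of $H_p$. Their number is at most $\operatorname{rank}K_0^W(\Sigma)$, for every $p$.*

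Part 1 applies to the delocalised traces of [NPRS] for all right-angled groups, without hyperbolicity. It also applies to those given by the cocentre basis of He and Schremmer [HS] for crystallographic groups with equal parameters. We do not construct delocalised traces in the remaining cases.

### Method

We deduce Theorem A from rapid decay for $W$ by a comparison inequality. It uses the theorem of Chen and Hu [CH] that Lusztig's $a$-function is bounded.

For Theorem B we use the bimodule resolution of $H_p$ attached to $\Sigma$; in affine type such resolutions appear in [OS]. From Lafforgue [L] we take the idea of conjugating a chain complex by an exponential of the distance and passing from $\ell^1$ to $\ell^2$ norms. His theorem does not apply, because for general $q$ there is no underlying group. In place of the Dirac–dual Dirac method, we prove that K-theory is generated by idempotents of *uniformly bounded* norm $\|\cdot\|_\omega$ (Theorem 6.1). Such idempotents survive a change of parameter of a fixed size.

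## 2. Bounded folding

Fix a reduced word for each element of $W$. Let $y=s_1\cdots s_n$ be one of these words. For $J\subseteq\{1,\dots,n\}$, let $y_J$ be the product with the letters in positions $J$ deleted. Given $x\in W$, put $c_i=x\prod_{j\le i,\ j\notin J}s_j$. Call $J$ *admissible* if $\ell(c_{i-1}s_i)<\ell(c_{i-1})$ for all $i\in J$. Multiplying one letter at a time gives
$$T_xT_y=\sum_{J\text{ admissible}}\Big(\prod_{i\in J}p_{s_i}\Big)T_{xy_J}. \tag{2.1}$$

We use the geometric representation, with simple roots $\alpha_s$ and invariant form normalised by $(\alpha_s,\alpha_s)=1$. Identify a root $\beta$ with the half-space $\{w\in W:w^{-1}\beta>0\}$. Two roots *cross* if all four sets $\pm\beta\cap\pm\gamma$ are nonempty. We use two known facts.

* Positive roots $\beta,\gamma$ are nested if and only if $(\beta,\gamma)\ge1$ [BH].
* There is a bound $N=N(W,S)$ on the size of a set of pairwise crossing roots [NR].

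The next lemma, and the strategy of producing crossing walls, are due to Chen and Hu [CH]. We include a short proof.

**Lemma 2.1.** *Every admissible set has at most $N$ elements.*

*Proof.* Put $y_i=s_1\cdots s_i$ and $b_i=y_ic_i^{-1}$. Let $R_i$ be the set of roots containing $1$ and $b_i$ but not $y_i$. Two members of $R_i$ cross unless they are nested. So it suffices to show, by induction, that $R_i$ contains an antichain for inclusion of size $\#(J\cap[1,i])$.

Since the word is reduced, no member of $R_{i-1}$ contains $y_i$. If $i\notin J$, then $b_i=b_{i-1}$, so $R_{i-1}\subseteq R_i$.

Let $i\in J$, and let $\Gamma\subseteq R_{i-1}$ be an antichain. Put $b=b_{i-1}$ and $\alpha=y_{i-1}\alpha_{s_i}$, and let $t$ be the reflection in $\alpha$. Then $y_i=ty_{i-1}$ and $b_i=tb$. Admissibility says that $b\notin\alpha$, so $\alpha\in R_i$.

Each $\beta\in\Gamma$ crosses $\alpha$, as the four elements $1,y_{i-1},b,y_i$ show. Hence $t\beta$ crosses $\alpha$ too. Neither $\beta$ nor $t\beta$ contains $y_i$. Thus $\beta\in R_i$ if and only if $tb\in\beta$, and $t\beta\in R_i$ if and only if $t\in\beta$. Using $t\beta=\beta-2(\alpha,\beta)\alpha$, we obtain:

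* if $(\alpha,\beta)\ge0$, then $b^{-1}t\beta>0$, so $\beta\in R_i$;
* if $(\alpha,\beta)\le0$, then $t\beta>0$, so $t\beta\in R_i$;
* if $\beta\supseteq t\gamma$ for some $\gamma\in\Gamma$, then $t,tb\in\beta$, so both $\beta$ and $t\beta$ lie in $R_i$. Call such a $\beta$ *high*.

Define $\beta'\in\{\beta,t\beta\}$ as follows. If $t\beta\in\Gamma$, put $\beta'=\beta$. Otherwise require $(\alpha,\beta')\le0$ if $\beta$ is high, and $(\alpha,\beta')\ge0$ if it is not. In all cases $\beta'\in R_i$.

Suppose that $\gamma'\subseteq\beta'$ for distinct $\beta,\gamma\in\Gamma$. As $\Gamma$ is an antichain, exactly one of the two roots was changed, and $t\gamma\subseteq\beta$. If $t\gamma$ or $t\beta$ were in $\Gamma$, then $t\gamma=\beta$ and neither root would have been changed. So neither is in $\Gamma$.

Now $\beta$ is high. The root $\gamma$ is not, since $t\delta\subseteq\gamma$ with $\delta\in\Gamma$ would give $\delta\subseteq t\gamma\subseteq\beta$, hence $t\gamma=\beta$. Therefore
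$$(\beta,\gamma)=(\beta',t\gamma')=(\beta',\gamma')-2(\alpha,\beta')(\alpha,\gamma')\ge(\beta',\gamma')\ge1.$$
So $\beta$ and $\gamma$ are nested, a contradiction. Thus $\{\alpha\}\cup\{\beta':\beta\in\Gamma\}$ is an antichain in $R_i$ of size $\#\Gamma+1$. ∎

## 3. Rapid decay

Write $f*g$ for the product in the group algebra $H_0$.

**Proposition 3.1.** *If $f,g\in H_p$ have nonnegative coefficients and are supported in length at most $n$, then*
$$\|fg\|_2\le(1+2n)^{N/2}(1+mn)^N\,\|f*g\|_2 .$$

*Proof.* Write $T_xT_y=\sum_zc_{x,y}^zT_z$. By (2.1) and Lemma 2.1,
$$\sum_zc_{x,y}^z\le(1+m\ell(y))^N.$$
Let $\Delta(z)=\{z_J:\#J\le N\}$, a set with at most $(1+\ell(z))^N$ elements. Taking adjoints gives $c_{x,y}^z=c_{x^{-1},z}^y$. So $c_{x,y}^z\neq0$ forces $y=x^{-1}z_J$ for an admissible $J$, and hence $xy\in\Delta(z)$.

Put $u(z,v)=\sum_{xy=v}f_xg_yc_{x,y}^z\ge0$. Then
$$(fg)_z=\sum_{v\in\Delta(z)}u(z,v),\qquad \sum_zu(z,v)\le(1+mn)^N(f*g)_v.$$
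Only elements $z$ with $\ell(z)\le2n$ occur. By Cauchy–Schwarz,
$$\|fg\|_2^2\le(1+2n)^N\sum_{v,z}u(z,v)^2\le(1+2n)^N\sum_v\Big(\sum_zu(z,v)\Big)^2 .$$
The claim follows. ∎

*Proof of (RD).* Coxeter groups have property RD, by Chatterji–Ruane [CR] applied to the cube complex of [NR]. That is, (RD) holds for $p=0$. Since $|fg|\le|f||g|$ coefficientwise, Proposition 3.1 gives $C_1$ and $d$, independent of $p$, with
$$\|fg\|_2\le C_1(1+n)^d\|f\|_2\|g\|_2$$
whenever both $f$ and $g$ are supported in length at most $n$.

Let $a$ be self-adjoint and supported in length at most $n$. Then
$$\|a^{2^{k+1}}\|_2\le C_12^{kd}(1+n)^d\|a^{2^k}\|_2^2.$$
The trace $a\mapsto a_1$ is faithful on $A_p$, so
$$\|a\|=\lim_k\|a^{2^k}\|_2^{2^{-k}}\le\|a\|_2\prod_{k\ge0}\big(C_12^{kd}(1+n)^d\big)^{2^{-k-1}}=2^dC_1(1+n)^d\|a\|_2 .$$
For general $a$, take real and imaginary parts. ∎

The rest of Theorem A follows from the next lemma, a standard argument going back to Jolissaint and Lafforgue.

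**Lemma 3.2.** *Let $\mathcal A$ be $H_p$, or $C_c(G)$ for a unimodular group with a proper continuous integer-valued length function $\ell$. Assume (RD), and put $\|a\|_{(\eta)}=\|(1+\ell)^\eta a\|_2$. For $\eta>d+1$, the completion $\mathcal A^\eta$ is a Banach algebra for a multiple of this norm. It is dense in the reduced C\*-algebra, and inverse-closed there (after adjoining units if necessary).*

*Proof.* Put $k=d+1$. Decomposing into spheres and using Cauchy–Schwarz bounds the operator norm of $|a|$ by a multiple of $\|a\|_{(k)}$. Subadditivity of $\ell$ then gives, for $\eta\ge k$,
$$\|ab\|_{(\eta)}\le C_\eta\big(\|a\|_{(\eta)}\|b\|_{(k)}+\|a\|_{(k)}\|b\|_{(\eta)}\big).$$
Let $\eta>k$ and $a\in\mathcal A^\eta$, and let $r_\eta,r_k$ be its spectral radii in $\mathcal A^\eta,\mathcal A^k$. The inequality applied to $a^na^n$ gives $r_\eta^2\le r_\eta r_k$. Hölder's inequality and $\|a^n\|_2\le\|a\|^{n-1}\|a\|_2$ give $r_k\le r_\eta^{k/\eta}\|a\|^{1-k/\eta}$. Hence $r_\eta\le\|a\|$.

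If $1+a$ is invertible in the C\*-algebra, choose $b\in\mathcal A$ such that $(1+a)(1+b)$ and $(1+b)(1+a)$ are at C\*-distance less than $1$ from $1$. Their Neumann series converge in the unitisation of $\mathcal A^\eta$, so $1+a$ is invertible there. ∎

### Families

A *family* is a compact Hausdorff space $X$ with a continuous map $p:X\to\mathcal P_m$. Let $H_X$ be the algebra of finite sums $\sum a_wT_w$ with $a_w\in C(X)$, multiplied at $x$ as in $H_{p(x)}$. Let $A_X$ and $B_X$ be its completions for $\sup_x\|a(x)\|$ and $\sup_x\|a(x)\|_\omega$.

For $a\in H_X$ supported in length at most $n$, (RD) gives in each fibre
$$\|(a^*a)^k\|_2\le\|a\|^{2k}\le C(1+2kn)^d\|(a^*a)^k\|_2 .$$
So $x\mapsto\|a(x)\|$ is a uniform limit of continuous functions. Thus $A_X$ is the section algebra of a continuous field with fibres $A_{p(x)}$. In particular, restriction to a closed subset is surjective, and sections can be glued over finite closed covers.

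## 4. Contracting the Davis complex

We refer to [D] for the following facts. The simplices of $\Sigma$ are the chains
$$\sigma=(wW_{I_0}\subsetneq\dots\subsetneq wW_{I_k})$$
with all $I_j$ spherical. Those with $w=1$ form a finite subcomplex $\Sigma_0$, which is a strict fundamental domain. Moussong's piecewise Euclidean metric on $\Sigma$ is $W$-invariant and CAT(0). Let $o$ be the vertex $\{1\}$.

The wall fixed by a reflection $t$ is convex and divides its complement into two open sides. The chamber $w\Sigma_0$ lies in the closure of the side of $o$ exactly when $\ell(tw)>\ell(w)$.

For $\sigma$ as above, put $I(\sigma)=I_0$. Let $w_\sigma$ be the shortest element of $wW_{I_0}$, and let $\rho(\sigma)$ be the distance from $o$ to the barycentre of $\sigma$.

Let $\mathcal C$ be the set of all simplices, including the empty simplex $\emptyset$ in degree $-1$. Put $I(\emptyset)=S$, $w_\emptyset=1$ and $\rho(\emptyset)=0$. The fibres of $\sigma\mapsto w_\sigma$ have at most $\nu$ elements, where $\nu$ counts the simplices of $\Sigma_0$, including $\emptyset$. Let $\partial$ be the augmented boundary operator, viewed as a $\mathcal C\times\mathcal C$ matrix.

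**Lemma 4.1.** *In a CAT(0) space, if $\operatorname{dist}(a,a')$ and $\operatorname{dist}(x,y)$ stay bounded and $\operatorname{dist}(a,x)\to\infty$, then*
$$\operatorname{dist}(a,x)-\operatorname{dist}(a,y)-\operatorname{dist}(a',x)+\operatorname{dist}(a',y)\to0 .$$

*Proof.* In a CAT(0) quadrilateral, the sum of the squared diagonals is at most the sum of the squared sides. So the corresponding alternating sum of squared distances has absolute value at most $\operatorname{dist}(a,a')^2+\operatorname{dist}(x,y)^2$. With $R=\operatorname{dist}(a,x)$, all four distances are $R+O(1)$. Expanding the squares shows that the displayed expression is $O(1/R)$. ∎

Write $u\preceq w$ if $\ell(w)=\ell(u)+\ell(u^{-1}w)$. Equivalently, every reflection $t$ with $\ell(tu)<\ell(u)$ satisfies $\ell(tw)<\ell(w)$. If $\tau$ is a face of $\sigma$, then $w_\tau\preceq w_\sigma$. For $x\in\Sigma$ put $w_x=w_\sigma$, where $\sigma$ is the carrier of $x$, the smallest simplex containing it.

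**Lemma 4.2.** *If $y$ lies on the geodesic $[o,x]$, then $w_y\preceq w_x$.*

*Proof.* A reflection $t$ fixing $x$ preserves the coset of which $w_x$ is the shortest element, so $\ell(tw_x)>\ell(w_x)$. Hence $\ell(tw_x)<\ell(w_x)$ holds exactly when the wall of $t$ strictly separates $x$ from $o$.

If a wall strictly separates $y$ from $o$, the geodesic meets it before $y$. By convexity it cannot meet it again after $y$. So the wall strictly separates $x$ from $o$. ∎

**Proposition 4.3.** *There is a column-finite integer matrix $h$ of degree $+1$ with $\partial h+h\partial=1$, and a constant $c$, with the following property. Each $b\in\{\partial,h\}$ is a sum $\sum_{j\ge0}b^{(j)}$, finite on each column, such that every column of $b^{(j)}$ has $\ell^1$-norm at most $c$, and $b^{(j)}_{\tau\sigma}\ne0$ implies*
$$w_\tau\preceq w_\sigma,\qquad \ell(w_\tau^{-1}w_\sigma)\le c(j+1),\qquad|\rho(\sigma)-\rho(\tau)-j|\le c. \tag{4.1}$$

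*Proof.* We use that $w\mapsto wo$ is a quasi-isometry. For $\partial$, put the ordinary boundary into $\partial^{(0)}$, and put the augmentation entry of a vertex $v$ into $\partial^{(\lfloor\rho(v)\rfloor)}$.

To construct $h$, let $\Phi(\lambda,x)$ be the point of $[x,o]$ at distance $\min(\lambda,\operatorname{dist}(x,o))$ from $x$. By convexity of the metric, $\Phi:[0,\infty)\times\Sigma\to\Sigma$ is Lipschitz.

Triangulate the prisms $[j,j+1]\times\sigma$ in the standard way. The cover of $\Sigma$ by open vertex stars has a positive Lebesgue number, by cocompactness. There are finitely many shapes of prisms, so after a fixed number of barycentric subdivisions $\Phi$ has a simplicial approximation $\phi$. Thus $\phi(z)$ always lies in the carrier of $\Phi(z)$.

Regard the prisms as subdivided oriented chains, and put
$$h^{(j)}\sigma=-\phi_*([j,j+1]\times\sigma)\qquad(\sigma\ne\emptyset).$$
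Put $h^{(0)}\emptyset=o$ and $h^{(j)}\emptyset=0$ for $j>0$. The column norms are uniformly bounded. If $j\ge\max_{x\in\sigma}\operatorname{dist}(o,x)$, then $\phi$ maps the prism to $o$, so $h^{(j)}\sigma=0$. Also $\phi_*(\{0\}\times\sigma)=\sigma$, since $\phi$ approximates the identity there. The boundary formula for prisms now gives $\partial h+h\partial=1$.

Suppose $h^{(j)}_{\tau\sigma}\ne0$ with $\sigma\neq\emptyset$. Then $\tau$ is a face of the carrier of some $y=\Phi(\lambda,x)$ with $x\in\sigma$ and $j\le\lambda\le j+1$. By Lemma 4.2,
$$w_\tau\preceq w_y\preceq w_x\preceq w_\sigma.$$
Since $j\le\operatorname{dist}(o,x)+\operatorname{diam}\sigma$, we have
$$\operatorname{dist}(x,y)=\operatorname{dist}(o,x)-\operatorname{dist}(o,y)=j+O(1).$$
This gives the other two conditions. ∎

Enlarge $c$ so that also $\operatorname{dist}(o,so)\le c$ for all $s\in S$. Then $|\rho(s\sigma)-\rho(\sigma)|\le c$.

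## 5. The resolution and its completions

Fix a family $X$ and $\omega\ge1+m$. Write $H,A,B$ for $H_X,A_X,B_X$, and $H_I$ for the $C(X)$-span of the $T_w$ with $w\in W_I$.

### The resolution

Consider the bimodule
$$\bigoplus_{\kappa}H\otimes_{H_{I(\kappa)}}H,$$
where $\kappa$ runs over the simplices of $\Sigma_0$, including $\emptyset$. It is a free right $H$-module with basis indexed by $\mathcal C$: the simplex $\sigma=w_\sigma\kappa$ corresponds to $T_{w_\sigma}\otimes1$ in the summand of $\kappa$. We write right-linear maps as $\mathcal C\times\mathcal C$ matrices over $H$.

Left multiplication by $a\in H$ has the form
$$\tilde\pi(a)=\pi(a)+aE,$$
where $E$ is the matrix unit at $(\emptyset,\emptyset)$ and $\pi(a)$ is supported on nonempty simplices. Deodhar's lemma describes the column of $\pi(T_s)$ at $\sigma\neq\emptyset$:

* If $s\sigma\ne\sigma$, it has entry $1$ in row $s\sigma$, entry $0$ or $p_s$ in row $\sigma$, and no other entry.
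* If $s\sigma=\sigma$, then $sw_\sigma=w_\sigma s'$ with $s'\in I(\sigma)$. The only entry is $T_{s'}$, in row $\sigma$.

For a scalar matrix $b$ supported on pairs with $w_\tau\preceq w_\sigma$, put
$$\hat b_{\tau\sigma}=b_{\tau\sigma}T_{w_\tau}^{-1}T_{w_\sigma}=b_{\tau\sigma}T_{w_\tau^{-1}w_\sigma}.$$
The map $b\mapsto\hat b$ is multiplicative. So $\hat\partial^2=0$ and $\hat\partial\hat h+\hat h\hat\partial=1$.

Let $\varepsilon_i$ be the $i$-th face map on simplices of dimension at least $\max(i,1)$, extended by zero. On each summand, $\hat\varepsilon_i$ is zero or a natural quotient map $H\otimes_{H_I}H\to H\otimes_{H_{I'}}H$ with $I\subseteq I'$. The augmentation becomes the multiplication map. Hence $\hat\varepsilon_i$ commutes with $\pi$, and $\hat\partial$ commutes with $\tilde\pi$.

For a matrix $M$ and a real $t\ge0$, define its conjugate
$$M_t=\big(2^{t(\rho(\tau)-\rho(\sigma))}M_{\tau\sigma}\big)_{\tau,\sigma}.$$
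We abbreviate $\hat\partial_t$ and $\hat h_t$ to $\partial_t$ and $h_t$.

### Two norms

We define two submultiplicative norms, possibly infinite, on row- and column-finite matrices over $H$. In each case we define the norm in a fibre and then take the supremum over $X$.

*The first norm.* Write $M=\sum_uM[u]T_u$ with scalar matrices $M[u]$, and put
$$\|M\|_\omega=\sum_u\omega^{\ell(u)}\|M[u]\|_{\ell^2\to\ell^2}.$$
We use the same formula for other index sets, in particular for $M_k(B)$ and for $\mathcal C\times\{1,\dots,k\}$.

On the summand of $\kappa\ne\emptyset$, the matrix $\pi(a)[u]$ vanishes unless $u\in W_{I(\kappa)}$. In that case its entries are $\langle aT_{w_\sigma},T_{w_\tau u}\rangle$, so it is a submatrix of the matrix of $a$ on $\ell^2(W)$. Only finitely many $u$ occur. Therefore
$$\|\pi(a)\|_\omega\le C_2\|a\|\qquad(a\in M_k(H)), \tag{5.1}$$
with $C_2$ independent of $k$ and $X$.

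*The second norm.* Let $(D,Y)$ be either $(A,\ell^2(W))$ or $(B,\ell^1_\omega(W))$. In each fibre, the norm of $D$ is the operator norm of left multiplication on $Y$. For a finitely supported column $\xi=(\xi_\sigma)$ with entries in $Y$, put
$$\|\xi\|_Y=\Big\|\sum_\sigma T_{w_\sigma}|\xi_\sigma|\Big\|_Y .$$
This is a norm, because the structure constants are nonnegative and the $T_w$ are invertible. Let $\|M\|_Y$ be the associated operator norm.

If $|M_{\tau\sigma}|\le M'_{\tau\sigma}$ coefficientwise, then $\|M\|_Y\le\|M'\|_Y$. We call this *domination*. The identity $T_{w_\tau}T_{w_\tau^{-1}w_\sigma}=T_{w_\sigma}$ gives
$$\|\hat b\|_Y\le\sup_\sigma\sum_\tau|b_{\tau\sigma}| . \tag{5.2}$$

The entries of $\pi(T_w)$ have nonnegative coefficients, and the multiplication map $\xi\mapsto\sum T_{w_\sigma}\xi_\sigma$ is left $H$-linear. So $\|\pi(|a|)\|_Y\le\||a|\|_D$. If $a$ is supported in length at most $n$, then $\pi(a)_r$ is dominated by $2^{crn}\pi(|a|)$. Hence
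$$\|\pi(a)_r\|_Y\le C(1+n)^d\,2^{crn}\,\|a\|_D . \tag{5.3}$$
For $D=A$ this uses (RD) and $\||a|\|_2\le\|a\|$. Domination also shows that $r\mapsto\pi(a)_r$ is norm continuous.

### The completions

Put $\|\cdot\|_{\max}=\max(\|\cdot\|_\omega,\|\cdot\|_Y)$. For $\bullet\in\{\omega,Y,\max\}$, let $\mathcal L_\bullet$ be the completion of the algebra of row- and column-finite matrices of finite norm. Let $\mathcal K_\bullet$ be the closure of the finitely supported matrices. It is a closed ideal.

Each norm is the supremum of the norms of the finite corners. So elements of $\mathcal L_\bullet$ are determined by their entries.

On columns supported in a fixed finite set $\Lambda\subset\mathcal C$, the norm $\|\xi\|_Y$ is equivalent to $\max_\sigma\|\xi_\sigma\|_Y$, uniformly over $X$. So the $\Lambda$-corners of $\mathcal K_\omega$ and $\mathcal K_{\max}$ are $M_\Lambda(B)$, and that of $\mathcal K_Y$ is $M_\Lambda(D)$. By continuity of $K_0$,
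$$K_0(\mathcal K_\omega)=K_0(\mathcal K_{\max})=K_0(B),\qquad K_0(\mathcal K_Y)=K_0(D). \tag{5.4}$$
The maps from $\mathcal K_{\max}$ to $\mathcal K_\omega$ and $\mathcal K_Y$ induce the identity and the natural map $K_0(B)\to K_0(D)$, respectively.

**Lemma 5.1.**

1. *For $t>0$, the matrices $\partial_t,h_t$ lie in $\mathcal L_Y$ and depend continuously on $t$. For $a\in H$ and $r\ge0$, we have $[\pi(a)_r,\partial_t]\in\mathcal K_Y$.*
2. *There is $t_1>0$ with $\partial_{t_1},h_{t_1}\in\mathcal L_{\max}$ and $[\pi(a),\partial_{t_1}]\in\mathcal K_{\max}$ for all $a\in H$. Both $t_1$ and a bound for the norms of $\partial_{t_1},h_{t_1}$ can be chosen independently of $X$.*

*Proof.* Let $b\in\{\partial,h\}$. By (4.1) and (5.2),
$$\|\hat b^{(j)}_t\|_Y\le c\,2^{-t(j-c)},$$
and each term is continuous in $t$. So the series over $j$ converges locally uniformly for $t>0$.

Each scalar matrix $\hat b^{(j)}_t[u]$ has at most $\nu$ nonzero entries in each row and column. Hence
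$$\|\hat b^{(j)}_t\|_\omega\le\nu c\,2^{-t(j-c)}\sum_{\ell(u)\le c(j+1)}\omega^{\ell(u)} .$$
The last sum grows at most exponentially in $j$. Choose $t_1$ so large that the right side is summable at $t=t_1$.

For the commutators it suffices to take $a=T_s$. By the same estimates, the row $\emptyset$ of $\partial_t$ is a convergent sum of finitely supported matrices, so it lies in the ideal. The rest of $\partial_t$ is the finite sum $\sum_i(-1)^i(\hat\varepsilon_i)_t$.

Write $(\hat\varepsilon_i)_t=(\hat\varepsilon_i)_rf$, where $f$ is the bounded diagonal matrix
$$f(\sigma)=2^{(t-r)(\rho(\varepsilon_i\sigma)-\rho(\sigma))},$$
with $f(\sigma)=0$ where $\varepsilon_i$ vanishes. Since $(\hat\varepsilon_i)_r$ commutes with $\pi(T_s)_r$,
$$[\pi(T_s)_r,(\hat\varepsilon_i)_t]=(\hat\varepsilon_i)_r\,Q\,g .$$
Here $Q$ is the off-diagonal part of $\pi(T_s)_r$, and $g$ is diagonal with $g(\sigma)=f(\sigma)-f(s\sigma)$.

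Both $(\hat\varepsilon_i)_r$ and $Q$ are bounded in both norms. For $Q$, use domination and the fact that it is a scalar weighted permutation matrix with bounded weights. Apply Lemma 4.1 to $o$, $so$ and the barycentres of $\sigma$ and $\varepsilon_i\sigma$. It gives $g(\sigma)\to0$ as $\sigma\to\infty$, so $g\in\mathcal K_{\max}$. ∎

## 6. Uniform generation of K-theory

**Theorem 6.1.** *For every family $X$, the map $K_0(B_X)\to K_0(A_X)$ is an isomorphism. There is a constant $L$, depending only on $(W,S)$, $m$ and $\omega$, such that $K_0(A_X)$ is generated by the classes of idempotents $f\in M_k(B_X)$, $k\ge1$, with $\|f\|_\omega\le L$.*

We use a standard correction of almost idempotents. If $\|b-b^2\|<1/4$ in a unital Banach algebra, then
$$\psi(b)=\tfrac12+\big(b-\tfrac12\big)\sum_{j\ge0}\binom{2j}{j}(b-b^2)^j \tag{6.1}$$
is an idempotent. It depends continuously on $b$. For bounded $b$, we have $\psi(b)-b\to0$ as $b-b^2\to0$.

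### An explicit index

Let $\mathcal K\subseteq\mathcal L$ be one of the three pairs of Section 5, or a matrix amplification of it. Write $\equiv$ for congruence modulo $\mathcal K$. Let $\Pi_+$ and $\Pi_-$ be the projections onto even and odd degrees.

For idempotents $a\equiv b$ in $\mathcal L$, put
$$Z=\begin{pmatrix}b&1-b\\1-b&b\end{pmatrix},\qquad P=Z\begin{pmatrix}a&0\\0&1-b\end{pmatrix}Z,\qquad P_0=\begin{pmatrix}1&0\\0&0\end{pmatrix}.$$
Then $Z^2=1$, and $P$ is an idempotent with $P\equiv P_0$. Define $\langle a,b\rangle=[P]-[P_0]\in K_0(\mathcal K)$. If $g\in\mathcal K$ is an idempotent orthogonal to $b$, then $a=b+g$ gives $P=\operatorname{diag}(1,g)$. So
$$\langle b+g,b\rangle=[g]. \tag{6.2}$$

A *cycle* is a pair $(e,F)$ of an even idempotent and an odd element with $F\equiv eFe$ and $F^2\equiv e$. Put
$$e_\pm=e\Pi_\pm,\qquad u=F\Pi_+,\qquad v=F\Pi_-,\qquad V=(1+u)(1-v)(1+u).$$
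Since $u^2=v^2=0$, the element $V$ has inverse $(1-u)(1+v)(1-u)$. Multiplying out gives $V\equiv1-e+u-v$, so $Ve_+V^{-1}\equiv e_-$. If the two defining congruences of the cycle are equalities, so is this one. Define
$$\operatorname{Ind}(e,F)=\langle Ve_+V^{-1},e_-\rangle\in K_0(\mathcal K).$$
The index is additive under direct sums and constant on norm continuous paths of cycles. In particular it depends on $F$ only modulo $\mathcal K$.

Suppose $\partial_t,h_t\in\mathcal L$, and let $e$ be an even idempotent with $[e,\partial_t]\in\mathcal K$. Put
$$\delta=e\partial_te,\qquad \zeta=eh_te,\qquad F_t(e)=\delta+\zeta\delta\zeta.$$
Then $\delta^2\equiv0$ and $\delta\zeta+\zeta\delta\equiv e$. It follows that $\delta\zeta\delta\equiv\delta$ and $\delta\zeta^2\delta\equiv0$, and hence $F_t(e)^2\equiv e$. If $e$ commutes with $\partial_t$, all of these are equalities. Write
$$\operatorname{Ind}_t(e)=\operatorname{Ind}(e,F_t(e)).$$

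### Proof of Theorem 6.1

**Step 1: a map $\gamma:K_0(A)\to K_0(B)$.** By (5.1), $\pi$ extends to a bounded homomorphism $A\to\mathcal L_\omega$. Its image commutes with $\partial_{t_1}$ modulo $\mathcal K_\omega$, by Lemma 5.1. For an idempotent $e\in M_k(A)$, put
$$\gamma[e]=\operatorname{Ind}_{t_1}(\pi(e))\in K_0(\mathcal K_\omega)=K_0(B).$$
Additivity and homotopy invariance show that $\gamma$ is a well-defined homomorphism.

**Step 2: $\gamma$ is inverse to the natural map.** It suffices to show, for both $D=A$ and $D=B$, that the composite
$$K_0(D)\to K_0(A)\xrightarrow{\ \gamma\ }K_0(B)\to K_0(D) \tag{6.3}$$
is the identity.

Approximate a given idempotent of $M_k(D)$ closely by $b\in M_k(H)$, with $\|b-b^2\|_D\le1/8$. Then $e=\psi(b)$ has the same class. The partial sums $e_j\in M_k(H)$ of (6.1) are supported in length $O(j)$ and satisfy $\|e-e_j\|_D=O(2^{-j})$.

Apply (5.3) to the entries of $e_{j+1}-e_j$ and $e_j^2-e_j$. It gives $r_0>0$ such that $\pi(e_j)_r$ converges in $M_k(\mathcal L_Y)$, uniformly for $0\le r\le r_0$, to an idempotent $\pi(e)_r$. For $r=0$ the convergence also holds in $M_k(\mathcal L_{\max})$, by (5.1).

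Thus $\operatorname{Ind}_{t_1}(\pi(e))$ is defined in $K_0(\mathcal K_{\max})$. By (5.4), the image of $[e]$ under (6.3) is this same index computed in $K_0(\mathcal K_Y)$.

In that group, Lemma 5.1 shows that $\operatorname{Ind}_t(\pi(e)_r)$ is defined and constant for $(r,t)\in[0,r_0]\times(0,\infty)$. We compute it at $r=t=r_0$. Put
$$e'=\pi(e)_{r_0},\qquad\tilde e=e'+eE=\lim_j\tilde\pi(e_j)_{r_0}.$$
The idempotent $\tilde e$ commutes with $\partial_{r_0}$ exactly. Since $\tilde e\equiv e'$, we may use $F=F_{r_0}(\tilde e)$ to compute the index. For this $F$ we have $V\tilde e_+V^{-1}=\tilde e_-$ exactly.

The empty simplex has odd degree, so $\tilde e_+=e'_+$ and $\tilde e_-=e'_-+eE$. By (6.2), the index is
$$\langle e'_-+eE,\ e'_-\rangle=[eE]=[e].$$

**Step 3: the uniform bound.** The group $K_0(A)$ is generated by classes of self-adjoint projections $e\in M_k(A)$, and these have norm at most $1$.

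We have $\gamma[e]=[P]-[P_0]$, where the four entries of $P$ are fixed noncommutative polynomials in $\pi(e)$, $\partial_{t_1}$, $h_{t_1}$ and $\Pi_\pm$. By (5.1) and Lemma 5.1, $\|P\|_\omega\le L_0$ for a constant $L_0$ independent of $e$, $k$ and $X$.

Let $\chi$ be the diagonal projection onto a finite set $\Lambda\subset\mathcal C$. Since $P\equiv P_0$,
$$\chi P\chi+(1-\chi)P_0\to P$$
as $\Lambda$ increases. For large $\Lambda$, we may therefore form $f=\psi(\chi P\chi)$ in the corner defined by $\chi$, which is a matrix algebra over $B$.

For $\Lambda$ large enough, $\|f\|_\omega\le L_0+1$, and the idempotent $f+(1-\chi)P_0$ is close enough to $P$ to be equivalent to it. Hence $\gamma[e]=[f]-[\chi P_0]$. By Step 2 this class maps to $[e]$ in $K_0(A)$. Take $L=L_0+1$. ∎

## 7. Proof of Theorem B

**Part 3.** Apply Theorem 6.1 to the circle $\mathbb T$ with constant parameter. Use the natural splitting $K_0(C(\mathbb T,D))=K_0(D)\oplus K_1(D)$ for Banach algebras $D$.

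**Part 1.** We prove that all evaluations $A_\Omega\to A_{p(x)}$ are K-theory isomorphisms whenever the family $\Omega$ is a compact convex subset of a Euclidean space. Take $\omega=2(1+m)$, and let $L$ be given by Theorem 6.1.

On $\ell^1_{1+m}(W)$, left multiplication by $T_s$ has norm at most $1+m$. Its versions for two parameters $p,p'$ differ by at most $\|p-p'\|_\infty$ in norm. By telescoping, the two versions of multiplication by $T_w$ differ by at most
$$\ell(w)(1+m)^{\ell(w)}\|p-p'\|_\infty\le\omega^{\ell(w)}\|p-p'\|_\infty.$$
So for $f\in M_k(\ell^1_\omega(W))$, independently of $k$,
$$\|f\cdot_pf-f\cdot_{p'}f\|_{M_k(A_p)}\le\|p-p'\|_\infty\|f\|_\omega^2 . \tag{7.1}$$

*Small families.* Suppose that $p(\Omega)$ has diameter at most $1/(5L^2)$. Fix $x_0\in\Omega$, and let $\mathcal J$ be the kernel of evaluation at $x_0$. Glue two copies of $\Omega$ at $x_0$, and consider the family
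$$X=(\Omega\vee\Omega)\times\mathbb T,$$
whose parameter is independent of the circle coordinate. Let $\iota:A_{\Omega\times\mathbb T}\to A_X$ put the same section on both copies. It splits the restriction to the first copy, whose kernel is $C(\mathbb T,\mathcal J)$. Therefore
$$\operatorname{coker}K_0(\iota)\cong K_0(\mathcal J)\oplus K_1(\mathcal J).$$

We show that $K_0(\iota)$ is onto. Let $f\in M_k(B_X)$ be an idempotent with $\|f\|_\omega\le L$. View it as a continuous function $X\to M_k(\ell^1_\omega(W))$. Let $g_\theta:X\to X$, $0\le\theta\le1$, contract both copies of $\Omega$ linearly to $x_0$, with $g_0$ the identity.

Then $f_\theta=f\circ g_\theta$ is a continuous path in $M_k(A_X)$. The value $f_\theta(x)$ is idempotent for the parameter $p(g_\theta x)$, so (7.1) gives $\|f_\theta^2-f_\theta\|\le1/5$. Hence $\psi(f_\theta)$ is a path of idempotents from $f$ to $\psi(f_1)$.

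The section $f_1$ agrees on the two copies, so $[f]=[\psi(f_1)]$ lies in the image of $K_0(\iota)$. These classes generate $K_0(A_X)$ by Theorem 6.1. Thus $K_*(\mathcal J)=0$, as required.

*General families.* Call $\Omega$ good if all its evaluations are K-theory isomorphisms. We use induction on $\dim\Omega$.

Suppose a hyperplane cuts $\Omega$ into good convex pieces $\Omega_1,\Omega_2$, with intersection $\Omega_0$ of smaller dimension. Then $\Omega_0$ is good, so $A_{\Omega_2}\to A_{\Omega_0}$ is a K-theory isomorphism. Its kernel is also the kernel of $A_\Omega\to A_{\Omega_1}$, which is therefore a K-theory isomorphism. The same holds with the two pieces exchanged, so $\Omega$ is good.

By uniform continuity of $p$, finitely many cuts reduce $\Omega$ to small families. So $\Omega$ is good.

The segment from $0$ to $p$ now gives $K_*(A_p)\cong K_*(C_r^*(W))$. Coxeter groups have the Haagerup property [BJS], so the assembly map $K_*^W(\Sigma)\to K_*(C_r^*(W))$ is an isomorphism by Higson–Kasparov [HK].

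**Part 2.** Form the map in the statement for the family $[0,1]\ni\theta\mapsto\theta p$. Apply Part 1 to $W$ and to each finite $W_I$. It shows that evaluation at either endpoint is an equivalence on both source and target. So it suffices to treat $p=0$.

Since $\Sigma=\operatorname{hocolim}_IW/W_I$, the map at $p=0$ is the Davis–Lück assembly map [DL] for $\Sigma$. It agrees with the Baum–Connes assembly map [K], and so is an equivalence. ∎

## 8. Applications

### Proof of Theorem C

Weyl-transitivity means that $G$ preserves the Weyl distance and is transitive on the pairs of chambers at each given Weyl distance. The group is generated by the compact stabilisers of the panels of one chamber, so it is unimodular.

Let $U$ be the stabiliser of that chamber. It is compact and open, and we give it volume $1$. We have $G=\bigsqcup_wUwU$, and we put $\ell(g)=\ell(w)$ on $UwU$. The functions $\operatorname{vol}(UwU)^{-1/2}1_{UwU}$ are orthonormal and multiply as the $T_w$, where $q_s+1$ is the size of an $s$-panel (see [D, §19.1] and [CLT]). So Theorem A gives (RD) for bi-$U$-invariant functions.

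We pass to all functions by the usual averaging argument (compare [CPS]). For $f\in C_c(G)$, put
$$f^\sharp(x)=\Big(\iint_{U\times U}|f(uxu')|^2\,du\,du'\Big)^{1/2}.$$
This function is bi-invariant and has the same $L^2$-norm as $f$. In
$$\langle f*g,k\rangle=\iint f(x)g(y)\overline{k(xy)}\,dx\,dy,$$
substitute $u_1xu_2^{-1}$ for $x$ and $u_2yu_3^{-1}$ for $y$, and average over $U^3$. For fixed $x,y$, the average is the trace of a product of three Hilbert–Schmidt operators on $L^2(U)$. Its absolute value is therefore at most $f^\sharp(x)g^\sharp(y)k^\sharp(xy)$. Thus
$$|\langle f*g,k\rangle|\le\langle f^\sharp*g^\sharp,k^\sharp\rangle ,$$
and $G$ satisfies (RD).

By Lemma 3.2 and the density theorem [Bo, Appendix A], the inclusion $\mathcal A^\eta\subseteq C_r^*(G)$ is a K-theory isomorphism for large $\eta$. The Banach algebra $\mathcal A^\eta$ is an *unconditional* completion of $C_c(G)$: its norm is monotone in $|f|$.

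We now use Lafforgue's theorem [L]. If $G$ acts continuously, properly and isometrically on a uniformly locally finite, weakly geodesic, strongly bolic metric space, then for every unconditional completion $\mathcal A(G)$ the assembly map $K_*^{\rm top}(G)\to K_*(\mathcal A(G))$ is an isomorphism. For $\mathcal A(G)=\mathcal A^\eta$, its composite with the map to $K_*(C_r^*(G))$ is the usual assembly map.

Here *weakly geodesic* asks for intermediate points up to a fixed additive error. *Strongly bolic* asks for midpoints satisfying the CAT(0) distance bound up to a fixed additive error, together with the conclusion of Lemma 4.1 (see [KS, L]). Every coarsely dense subset of a CAT(0) space has these properties.

The Davis realisation of the building is CAT(0) [D, Theorem 18.3.1]. Its chamber centres form a $G$-invariant, coarsely dense, uniformly locally finite subset on which $G$ acts properly. So Lafforgue's theorem applies, and the assembly map is an isomorphism.

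Finally, complete Kac–Moody groups over finite fields act properly and strongly transitively, hence Weyl-transitively, on their locally finite buildings. ∎

### Proof of Corollary D

(1) By Marquis [M], every $w$ can be brought to minimal length in its conjugacy class by steps $w\mapsto sws$ that do not increase length.

A step that preserves length preserves $\varphi(T_w)$. Indeed, either $sws=w$, or $T_w$ and $T_{sws}$ are the two products of $T_s$ with one basis element. For a step that decreases length,
$$\varphi(T_w)=\varphi(T_{sws}T_s^2)=\varphi(T_{sws})+p_s\varphi(T_{sw}).$$
By induction on length, $|\varphi(T_w)|\le C_\varphi(1+m)^{\ell(w)}$. So $\varphi$ is continuous on $B_p$. It pairs with $K_0(B_p)$, which equals $K_0(A_p)$ by Theorem B(3).

(2) The von Neumann algebra generated by $A_p$ is finite. So an irreducible subrepresentation $\vartheta$ of $\ell^2(W)$ is finite-dimensional. Its central projection $z$ is a multiple of $\sum_w\overline{\operatorname{Tr}\vartheta(T_w)}\,T_w$. Hence the numbers
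$$a_n=\sum_{\ell(w)=n}|\operatorname{Tr}\vartheta(T_w)|^2=\sum_{\ell(w)=n}\operatorname{Tr}\big(\vartheta(T_w)\otimes\overline{\vartheta(T_w)}\big)$$
are summable.

The matrices on the right are multiplicative along reduced words, and the ShortLex words form a regular language [BH]. So $(a_n)$ satisfies a linear recurrence. A linearly recurrent sequence tending to zero decays exponentially, so $z\in A_p$ by Theorem A.

Thus each such $\vartheta$ splits off a matrix algebra as a direct summand of $A_p$. Inequivalent representations give independent summands $\mathbb Z$ of $K_0(A_p)\cong K_0^W(\Sigma)$. This group is finitely generated, because $\Sigma$ is a finite proper $W$-CW complex. ∎
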